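\documentclass[a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{assI}{Assumptions I}
\newtheorem*{assII}{Assumptions II}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hi}{\mathscr{H}}
\newcommand{\Gi}{\mathscr{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\G}{\Gamma}
\newcommand{\dd}{\partial}
\newcommand{\fast}{\rightsquigarrow}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1}}
\DeclareMathOperator{\dist}{dist}

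\title{Bilinear quantum systems with localized fields:\\
reachable sets and minimal time of control}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A field acting on only a part of a network cannot move a quantum particle
arbitrarily fast. In this paper we determine how fast it can do so. We consider
the bilinear Schr\"odinger equation with one scalar control on a compact graph
or manifold, with a potential localized in a connected open set $\omega$. For
every time $T$, we give an exact formula for the distance from any target to the
set of states reachable at time $T$. The closure of this set is the intersection
of the unit sphere with a convex set, and the only obstructions to control are
the approximate free solutions that vanish on $\omega$. The result holds for
generic continuous potentials, and for all smooth potentials without critical
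points on an external Dirichlet edge. It expresses the minimal time of global
approximate controllability by a variational problem in which neither the
control nor the potential appears. On any compact graph this time is comparable
to a resolvent constant. For a star-shaped network controlled on one edge, it is
finite if and only if the ratios of the other lengths are badly approximable.
\end{abstract}

\section{Introduction}

Metric graphs are the standard one-dimensional models for electrons in
conjugated molecules and for waves in networks of thin wires (see \cite{BK}).
An external field often reaches only a portion of such a structure, and a
quantum state stays coherent only for a limited time. One therefore wants to
know how long a localized field needs in order to produce a prescribed state.
We answer this question for the bilinear Schr\"odinger equation
\begin{equation}\label{BSE}\tag{BSE}
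\begin{cases}
i\dd_t\psi(t)=A\psi(t)+u(t)B\psi(t),\qquad t\in(0,T),\\
\psi(0)=\psi_0.
\end{cases}
\end{equation}
Here $A=-\Delta$ on a compact graph or manifold, and $B$ is the multiplication
by a real potential $\mu$ which vanishes outside an open set $\omega$. The
control is $u\in L^2((0,T),\R)$, with no bound on its size.

Much is known when the time is free. Exact controllability in $L^2$ is excluded
by Ball, Marsden and Slemrod \cite{BMS}, but it holds locally in smoother spaces
on an interval \cite{BL}. Global approximate controllability in large time holds
under spectral assumptions \cite{BCCS,Ner10}. The study of networks began with
Duca \cite{Duca}, whose main example is a star graph with a field on a single
edge. In that work the control time depends on the two states and is not
estimated.

The known results on the time are of two kinds. With suitable fields acting on
the whole domain, it can be arbitrarily small. This was proved for phases by
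Duca and Nersesyan \cite{DN}, and for general states by Beauchard and Pozzoli
\cite{BP}; see \cite{BDR,Ner26} for exact controllability on the circle. In the
opposite direction, Beauchard, Coron and Teismann \cite{BCT} showed that a
positive time may be necessary, and raised the problem of quantifying it.
Beschastnyi, Boscain and Sigalotti \cite{BBS} proved that a positive time is
necessary whenever the potential is constant on an open set. The minimal time
for a bilinear wave equation is studied in \cite{BPP}.

To our knowledge, for no bilinear Schr\"odinger PDE has a positive and finite
minimal time of global controllability been characterized. The problem presents
three difficulties.
\begin{itemize}
\item The final state depends nonlinearly on $u$. Even in finite dimension,
minimal times are known only in special cases \cite{KBG}, and convex relaxations
generally give only bounds \cite{ZKPM,NB}.
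\item The methods based on resonant averaging need a time that grows with the
required accuracy. On graphs they also meet arbitrarily small spectral gaps.
\item The small-time methods have no effect outside $\omega$, so they do not
describe the exchange between $\omega$ and the rest of the domain.
\end{itemize}

We proceed in three stages. First, we show that if the state can be controlled
quickly inside $\omega$, then the problem is convex: the region $\omega$ stores
any spare probability, and the conservation of the norm becomes an inequality.
Duality then gives the exact reachable set at every time. Second, we prove that
one scalar control does act quickly inside $\omega$, for generic and for explicit
potentials. Third, we estimate the resulting minimal time on an arbitrary compact
graph. The statements concern approximate controllability in $L^2$. The lower
bounds apply a fortiori to exact controllability in any dense class of states.

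\bigskip
\noindent{\bf\underline{Star-shaped network}}
\medskip

\noindent
Let $\Gi$ be a star graph with $N\geq2$ edges $e_1,\dots,e_N$. We identify $e_j$
with $(0,L_j)$, the central vertex being at $L_j$. The domain of $A=-\Delta$
consists of the edgewise $H^2$ functions such that
\[
\psi^1(0)=\dots=\psi^N(0)=0,\qquad \psi^1(L_1)=\dots=\psi^N(L_N),\qquad
\sum_{j=1}^N\dd_x\psi^j(L_j)=0 .
\]
The field acts on $e_1$ only, that is, $B\psi=(\mu\psi^1,0,\dots,0)$. We denote
by $\G^u_T$ the propagator of \eqref{BSE}, and by
$d(\phi,\psi)=\arccos\operatorname{Re}\langle\phi,\psi\rangle$ the geodesic
distance on the unit sphere of $L^2$. A \emph{unit test curve} is a function
$z\in C^1([0,T],L^2)\cap C^0([0,T],D(A))$ such that $z(t)$ has norm one and
vanishes on $e_1$ for all $t$. Its \emph{defect} is
\[
\ell(z)=\int_0^T\|i\dd_tz+\Delta z\|_{L^2}\,dt .
\]
We call $T_*\in[0,\infty]$ the infimum of the times $T$ at which every unit
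state can be steered arbitrarily close to every other one.

\begin{theorem}\label{star}
Let $\mu\in C^\infty([0,L_1],\R)$ satisfy $\mu'\neq0$ on $[0,L_1)$. The lengths
$L_j>0$ are arbitrary.

\step{1)} For all $T>0$ and all unit states $\psi_0,\psi_1$,
\[
\inf_u d(\G^u_T\psi_0,\psi_1)
=\sup_z\Big(\big|d(z(T),\psi_1)-d(z(0),\psi_0)\big|-\ell(z)\Big)_+ ,
\]
where $z$ runs over the unit test curves.

\step{2)} $T_*$ is the infimum of the times $T$ for which every unit test curve
on $[0,T]$ has defect at least $\pi$. In particular, it depends neither on $\mu$
nor on $L_1$.

\step{3)} Let $\gamma\geq0$ be the infimum of
$\pi^2|n^2/L_i^2-m^2/L_j^2|$ over the pairs $(n,i)\neq(m,j)$ with $n,m\geq1$ and
$i,j\geq2$. Then
\[
\frac{2\pi}{\gamma}\leq T_*\leq\frac{C}{\gamma},
\]
where $C$ depends only on $N$ and on positive upper and lower bounds for
$L_2,\dots,L_N$. Hence $T_*$ is finite if and only if all the ratios $L_i/L_j$
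with $2\leq i<j\leq N$ are badly approximable.
\end{theorem}

Recall that $\alpha$ is badly approximable when
$\inf_{m\geq1}m\dist(m\alpha,\mathbb Z)>0$. Quadratic irrationals have this
property, and almost no real number has it.

The theorem covers the example of \cite{Duca}, where $N=3$ and
$\mu(x)=(x-L_1)^4$. For the lengths $(\pi,\pi\sqrt2,\pi\sqrt3)$ mentioned there,
$\gamma=1/6$, so $12\pi\leq T_*<\infty$. For almost all lengths, no single time
serves all pairs of states. Badly approximable ratios also govern a linear
control problem on a symmetric four-edge star, studied by Ammari, Duca, Joly and
Le Balc'h \cite{ADJL}.

\bigskip
\noindent{\bf\underline{Scheme of the work}}
\medskip

\noindent
Section \ref{prelim} fixes the notation and proves a tracking lemma. Section
\ref{main} states the abstract result, Theorem \ref{abstract}, with its versions
for graphs and manifolds, and deduces Theorem \ref{star}. The abstract result is
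proved in Section \ref{convex}. Section \ref{inside} treats the fast control
inside $\omega$, and Section \ref{graphs} estimates the minimal time on graphs.
Appendix \ref{appdual} contains a duality lemma. Appendix \ref{appwall} contains
the construction near a Dirichlet vertex which is needed for the explicit
potentials.

\section{Preliminaries}\label{prelim}

\subsection{Mathematical framework and notations}

Let $\Hi$ be a complex Hilbert space with unit sphere $\Sp$. We write
$(\phi,\psi)=\operatorname{Re}\langle\phi,\psi\rangle$, and
$d(\phi,\psi)=\arccos(\phi,\psi)$ on $\Sp$. Let $A$ be self-adjoint, let $\KK$ be
a closed subspace, and let $Q$ be the orthogonal projector onto $\KK^\perp$. The
operator $B$ is bounded and symmetric, and $BQ=0$. Every $u\in L^2((0,T),\R)$
defines a unitary propagator $\G_t^u$ for the mild solutions of \eqref{BSE}. We
set
\[
P=i\dd_t-A,\qquad \XX_T=C^1([0,T],\Hi)\cap C^0([0,T],D(A)),\qquad
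D_\perp=D(A)\cap\KK^\perp .
\]
For $\psi\in\XX_T$, Duhamel's formula reads
\begin{equation}\label{duhamel}
(\G^u_t)^{-1}\psi(t)=\psi(0)
-i\int_0^t(\G^u_s)^{-1}\big(P\psi(s)-u(s)B\psi(s)\big)\,ds .
\end{equation}

In the \emph{geometric setting}, $\Hi=L^2(X)$ and $A=-\Delta$, where $X$ is one
of the following spaces.
\begin{itemize}
\item A compact connected metric graph, with Neumann--Kirchhoff conditions at the
internal vertices and Dirichlet or Neumann conditions at the external ones.
\item A smooth compact connected Riemannian manifold, with Dirichlet conditions
if it has a boundary.
\end{itemize}
Moreover, $\omega\subset X$ is a nonempty connected open set whose boundary has
measure zero, and which does not meet $\dd X$ in the case of a manifold. We take
$\KK=L^2(\omega)$, extending functions by zero. Finally, $B$ is the
multiplication by a bounded real function $\mu$ which vanishes outside $\omega$.

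\subsection{Fast transitions}

\begin{defi}
We write $\phi\fast\psi$ when, for every $\epsilon>0$, there are
$\tau\in(0,\epsilon)$ and a control $u$ such that
$\|\G^u_\tau\phi-\psi\|<\epsilon$.
\end{defi}

\begin{lemma}\label{basic}
{\bf 1)} The relation $\fast$ is transitive and closed in $\Hi\times\Hi$.

\noindent{\bf 2)} For all $a\in\R$ and $\psi\in\Hi$, we have
$\psi\fast e^{iaB}\psi$.

\noindent{\bf 3)} If $\phi\fast\psi$ and $y\in\overline{D_\perp}$, then
$y+\phi\fast y+\psi$.

\noindent{\bf 4)} In the geometric setting, let $\check u(t)=u(\tau-t)$. Then
$\|\G^{\check u}_\tau\overline\psi-\overline\phi\|=\|\G^u_\tau\phi-\psi\|$. In
particular, $\phi\fast\psi$ implies $\overline\psi\fast\overline\phi$.
\end{lemma}

\begin{proof}
The first point follows from unitarity. For the second, the control $u=-a/\tau$
gives $\G^u_\tau=e^{i(aB-\tau A)}$. This tends strongly to $e^{iaB}$ as
$\tau\to0$, because the generators converge on the common core $D(A)$
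\cite[Theorems VIII.21 and VIII.25]{RS}. For $y\in D_\perp$, formula
\eqref{duhamel} gives $\|\G^u_\tau y-y\|\leq\tau\|Ay\|$ for every $u$. This proves
the third point, by linearity and closedness. The last one holds because
$t\mapsto\overline{\G^u_{\tau-t}\phi}$ solves \eqref{BSE} with control
$\check u$.
\end{proof}

The next lemma says that a source term can be simulated when its infinitesimal
effect is a fast transition.

\begin{lemma}\label{track}
Let $\psi\in\XX_T$, $g\in C^0([0,T],\Hi)$ and $C>0$. Assume that, for all
$t\in[0,T]$ and $\delta\in(0,1)$, there is $\xi\in\Hi$ with
\[
\psi(t)\fast\xi,\qquad \big\|\xi-\big(\psi(t)-i\delta g(t)\big)\big\|\leq C\delta^2 .
\]
If $\phi_0\fast\psi(0)$ and $\psi(T)\fast\phi_1$, then
$\inf_u\|\G^u_T\phi_0-\phi_1\|\leq\int_0^T\|P\psi-g\|\,dt$.
\end{lemma}

\begin{proof}
Let $\delta=T/n$ and $t_j=j\delta$, and let $\xi_j$ be associated with
$(t_j,\delta)$. Since $g([0,T])$ is compact,
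$\int_0^\delta e^{isA}g(t_j+s)\,ds=\delta g(t_j)+o(\delta)$ uniformly in $j$. By
\eqref{duhamel} with $u=0$,
\[
\|\psi(t_{j+1})-e^{-i\delta A}\xi_j\|
\leq\int_{t_j}^{t_{j+1}}\|P\psi-g\|\,dt+o(\delta).
\]
Fix $n$. We concatenate controls realizing
$\phi_0\fast\xi_0$, $\psi(t_1)\fast\xi_1$, \dots,
$\psi(t_{n-1})\fast\xi_{n-1}$, $\psi(T)\fast\phi_1$, separated by $n$ free
evolutions of length $\delta$. The $n+1$ fast transitions have durations and
errors as small as we wish. We shorten the first free evolution so that the total
time is exactly $T$. This adds an arbitrarily small error, by the continuity of
$t\mapsto e^{-itA}\xi_0$. By unitarity the errors add up, and the infimum is at
most $\int_0^T\|P\psi-g\|\,dt+n\,o(T/n)$. Let $n\to\infty$.
\end{proof}

\section{Main results}\label{main}

\subsection{Abstract controllability result}

\begin{assI}
The space $D_\perp$ is dense in $\KK^\perp$. The space $\KK$ is infinite
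dimensional, and $\KK_0=\{\xi\in D(A)\cap\KK:\ A\xi\in\KK\}$ is dense in $\KK$.
\end{assI}

\begin{assII}
For all $f_0,f_1\in\KK$ with $\|f_0\|=\|f_1\|$, we have $f_0\fast f_1$.
\end{assII}

Assumptions I express the locality of $A$. They always hold in the geometric
setting, as one sees with smooth functions supported away from $\dd\omega$, from
$\dd X$ and from the vertices. Assumptions II concern only the states located in
$\omega$. We introduce the test curves and their defect,
\[
\ZZ_T=\{z\in\XX_T:\ z(t)\in\KK^\perp\ \ \forall t\},\qquad
\ZZ^1_T=\{z\in\ZZ_T:\ \|z(t)\|=1\ \ \forall t\},\qquad
\ell(z)=\int_0^T\|Pz\|\,dt,
\]
and the two quantities
\[
\Theta(T)=\inf_{z\in\ZZ^1_T}\ell(z),\qquad
\sigma=\inf\big\{\|(A-\lambda)y\|:\ \lambda\in\R,\ y\in D_\perp\cap\Sp\big\}.
\]
If $\KK=\Hi$, both are infinite and the supremum in \eqref{formula} below is
zero.

\begin{defi}
The \eqref{BSE} is \emph{approximately controllable in time $T$} when
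$\inf_u\|\G^u_T\psi_0-\psi_1\|=0$ for all $\psi_0,\psi_1\in\Sp$. The
\emph{minimal time} $T_*$ is the infimum of such $T$.
\end{defi}

\begin{theorem}\label{abstract}
Let Assumptions I and II be satisfied, and let $T>0$.

\step{1)} For all $\psi_0,\psi_1\in\Sp$,
\begin{equation}\label{formula}
\inf_u d(\G^u_T\psi_0,\psi_1)
=\sup_{z\in\ZZ^1_T}\Big(\big|d(z(T),\psi_1)-d(z(0),\psi_0)\big|-\ell(z)\Big)_+ .
\end{equation}

\step{2)} For $\psi_0\in\Sp$, the closure of
$\{\G^u_T\psi_0:\ u\in L^2((0,T),\R)\}$ is the intersection of $\Sp$ with the
closed convex set
\[
\big\{\psi\in\Hi:\ (z(T),\psi)\leq(z(0),\psi_0)+\ell(z)\quad
\forall z\in\ZZ_T\big\}.
\]

\step{3)} The \eqref{BSE} is approximately controllable in time $T$ if and only
if $\Theta(T)\geq\pi$. The function $\Theta$ is nondecreasing and superadditive,
and
\[
T_*=\inf\{T>0:\ \Theta(T)\geq\pi\}\geq\pi/\sigma .
\]
In particular, $T_*<\infty$ if and only if $\Theta$ is not identically zero.
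\end{theorem}

\begin{proof}
See Section \ref{convex}.
\end{proof}

The inequality ``$\geq$'' in \eqref{formula} is elementary. It is a speed limit
of Mandelstam--Tamm type \cite{MT,AA}, in the spirit of the obstructions in
\cite{BCT,BBS}. The content of the theorem is the opposite inequality. The lower
bound remains valid when $u(t)B$ is replaced by any bounded real potential
$V(t,x)$ vanishing outside $\omega$. Thus one scalar control achieves, in the
same time, everything that such potentials can achieve.

\begin{prop}\label{potentials}
In the geometric setting, Assumptions II hold in the following cases.

\step{1)} The potential $\mu$ belongs to a suitable residual subset of the Banach
space of continuous real functions on $X$ which vanish outside $\omega$.

\step{2)} $X$ is a graph, $\omega=(0,L)$ is an edge or an initial segment of an
edge, and $0$ is an external Dirichlet vertex. The potential $\mu$ is smooth on
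$[0,L)$ and $\mu'\neq0$ on $[0,L)$.
\end{prop}

\begin{proof}
See Section \ref{inside}.
\end{proof}

On a graph $\dd\omega$ is finite. We regard its points as vertices, so that each
open edge is contained in $\omega$ or disjoint from it.

\begin{theorem}\label{resolvent}
Let $X$ be a compact graph with $\overline\omega\neq X$, and let Assumptions II be
satisfied. Then
\[
\pi/\sigma\leq T_*\leq C/\sigma ,
\]
where $C$ depends only on the number of edges and on positive upper and lower
bounds for their lengths. In particular, $T_*>0$, and $T_*<\infty$ if and only if
$\sigma>0$.
\end{theorem}

\begin{proof}
See Section \ref{graphs}.
\end{proof}

\begin{remark}
One may prefer to allow all times up to $T$, as in \cite{BBS}, or to identify
states which differ by a constant phase. This lowers the minimal time by a factor
of at most two. Indeed, if $T<T_*/2$, superadditivity gives $z\in\ZZ^1_T$ with
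$\ell(z)<\pi/2$. By \eqref{speed} below, $\G^u_tz(0)$ stays at distance at least
$\pi/2-\ell(z)$ from $\KK\cap\Sp$, for all $t\leq T$ and all $u$.
\end{remark}

\subsection{Proof of Theorem \ref{star}}

The first two points follow from Theorem \ref{abstract} and Proposition
\ref{potentials} with $\omega=e_1$. In particular, $T_*$ does not depend on $L_1$,
and neither does $\sigma$. To estimate them we may take $L_1=L_2$. By Theorem
\ref{resolvent}, it suffices to prove that $\gamma/C\leq\sigma\leq\gamma/2$.

\step{1) Description of $D_\perp$.} Let $(f_p)$ be the family of the functions
$\sqrt{2/L_j}\sin(n\pi x/L_j)$ on $e_j$, with $j\geq2$ and $n\geq1$. Let
$\nu_p=n^2\pi^2/L_j^2$ and $c_p=\dd_xf_p(L_j)$, so that $c_p^2=2\nu_p/L_j$ and
$\gamma=\inf_{p\neq q}|\nu_p-\nu_q|\leq C$. An element of $D_\perp$ vanishes at
the central vertex. Hence $D_\perp$ consists of the sums $y=\sum y_pf_p$ with
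\[
\sum\nu_p^2|y_p|^2<\infty,\qquad \sum c_py_p=0,
\]
and $\|(A-\lambda)y\|^2=\sum(\nu_p-\lambda)^2|y_p|^2$. The choice
$y=c_qf_p-c_pf_q$ and $\lambda=(\nu_p+\nu_q)/2$ gives $\sigma\leq\gamma/2$.

\step{2) Lower bound for $\sigma$.} Assume $\gamma>0$. Let $y\in D_\perp$,
$\lambda\in\R$ and $f=(A-\lambda)y$. Choose $p$ such that $\nu_p$ is closest to
$\lambda$. Then $|\nu_q-\lambda|\geq|\nu_q-\nu_p|/2$ for all $q$. By this and the
constraint $\sum c_qy_q=0$,
\[
\sum_{q\neq p}|y_q|^2\leq\frac{4\|f\|^2}{\gamma^2},\qquad
|y_p|^2\leq4\|f\|^2\sum_{q\neq p}\frac{c_q^2}{c_p^2(\nu_q-\nu_p)^2}.
\]
In the last sum, the terms with $\nu_q\leq2\nu_p$ contribute at most
$C/\gamma^2$, because the $\nu_q$ are $\gamma$-separated. The other terms
contribute at most $C\sum_q1/\nu_q\leq C$. Thus $\|y\|\leq C\|f\|/\gamma$.

\step{3) Conclusion.} The gaps between two $\nu_p$ of the same edge are bounded
below. For two different edges and $\alpha=L_i/L_j$,
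\[
n^2/L_i^2-m^2/L_j^2=L_i^{-2}(n+\alpha m)(n-\alpha m).
\]
These numbers are bounded away from zero exactly when $\alpha$ is badly
approximable. \qed

\subsection{Controllability on other graphs and on manifolds}

\begin{coro}\label{obs}
In the geometric setting, let Assumptions II be satisfied. Suppose that, for some
$T,K>0$,
\begin{equation}\label{observability}
\|f\|^2\leq K^2\int_0^T\|e^{-itA}f\|^2_{L^2(\omega)}\,dt,\qquad\forall f\in\Hi .
\end{equation}
Then $T_*\leq T\lceil\pi K\sqrt T\rceil$.
\end{coro}

\begin{proof}
Let $z\in\ZZ^1_T$. By \eqref{duhamel}, $\|e^{-itA}z(0)-z(t)\|\leq\ell(z)$. Since
$z(t)$ vanishes on $\omega$, \eqref{observability} gives $1\leq K\sqrt T\,\ell(z)$.
We conclude by the superadditivity of $\Theta$.
\end{proof}

Inequality \eqref{observability} holds on a closed manifold if every geodesic of
some fixed length meets $\omega$ \cite{Leb}. It holds for every $\omega$ on the
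torus $\R^n/2\pi\mathbb Z^n$ \cite{AM} and on closed hyperbolic surfaces
\cite{Jin}. On a graph, it holds if $\omega$ meets every cycle and every path
joining two external vertices \cite{ADJL}. In all these cases, if
$\overline\omega\neq X$, a generic continuous potential has a minimal time that is
positive, finite, and given by Theorem \ref{abstract}.

For instance, on a tadpole graph $T_*<\infty$ for all lengths when $\omega$ is an
arc of the head. When $\omega$ is the tail, some eigenfunctions vanish on $\omega$,
so $\sigma=0$ and $T_*=\infty$. On the round sphere $S^2$, we have $T_*=\infty$ if
$\overline\omega$ misses the equator. Indeed, the harmonics $(x_1+ix_2)^n$, cut off
near the equator, show that $\sigma=0$.

\section{Proof of the abstract result}\label{convex}

\subsection{The lower bound}

Let $z\in\ZZ_T$. Since $Bz=0$, formula \eqref{duhamel} shows that the curve
$t\mapsto(\G^u_t)^{-1}z(t)$ has speed $\|Pz(t)\|$, whatever the control. If
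$z\in\ZZ^1_T$, this curve lies on $\Sp$. Therefore
\begin{equation}\label{speed}
\|z(T)-\G^u_Tz(0)\|\leq\ell(z)\quad(z\in\ZZ_T),\qquad
d\big(z(T),\G^u_Tz(0)\big)\leq\ell(z)\quad(z\in\ZZ^1_T).
\end{equation}
The second estimate and the triangle inequality give ``$\geq$'' in
\eqref{formula}. The first one shows that every reachable state belongs to the
convex set of point {\bf 2)}.

\subsection{Convex relaxation}

We replace \eqref{BSE} by a linear problem, with an arbitrary source in $\KK$ and
a constraint on the norm of the state. Let
\[
\YY_T=\{\psi\in\XX_T:\ P\psi(t)\in\KK\ \ \forall t\},\qquad
\CC_T=\overline{\big\{(\psi(0),\psi(T)):\ \psi\in\YY_T,\
\max\nolimits_t\|\psi(t)\|\leq1\big\}} .
\]
The set $\CC_T\subset\Hi\times\Hi$ is convex and weakly compact. It contains
$(x,e^{-iTA}x)$ whenever $\|x\|\leq1$. We now show that nothing is lost in this
relaxation. A related use of spare dimensions makes quantum query complexity a
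semidefinite program \cite{BSS}; see \cite{Yol} for its interpretation as a
control problem.

\begin{prop}\label{realize}
Let $(x,y)\in\CC_T$, and let $\phi_0,\phi_1\in\Sp$ satisfy $Q\phi_0=Qx$ and
$Q\phi_1=Qy$. Then $\inf_u\|\G^u_T\phi_0-\phi_1\|=0$.
\end{prop}

\begin{proof}
By Assumptions I and II and Lemma \ref{basic},
\begin{equation}\label{same}
\|\phi\|=\|\phi'\|\quad\text{and}\quad Q\phi=Q\phi'
\qquad\Longrightarrow\qquad\phi\fast\phi' .
\end{equation}
Choose $\psi\in\YY_T$ with $\max_t\|\psi(t)\|<1$ and with endpoints close to
$(x,y)$.

\step{1) Storing the missing probability.} Fix $\xi_0\in\KK_0\cap\Sp$ and set
\[
\widetilde\psi(t)=\psi(t)+c(t)\xi_0,\qquad
c=-b+\sqrt{b^2+1-\|\psi\|^2},\qquad b=(\xi_0,\psi).
\]
The function $c$ is $C^1$ and $A\xi_0\in\KK$, so $\widetilde\psi\in\YY_T$. Moreover,
$\|\widetilde\psi(t)\|=1$ and $Q\widetilde\psi=Q\psi$. Hence
$r(t)=\|(1-Q)\widetilde\psi(t)\|$ is bounded below by some $r_0>0$.

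\step{2) Simulating the source.} Let $g=P\widetilde\psi$, which takes values in
$\KK$. Differentiating $\|\widetilde\psi\|^2=1$ gives $(\widetilde\psi,ig)=0$. Thus
$v=(1-Q)\widetilde\psi(t)-i\delta g(t)\in\KK$ satisfies
$\|v\|^2=r(t)^2+\delta^2\|g(t)\|^2$. Let
$\xi=Q\widetilde\psi(t)+r(t)v/\|v\|$. Then $\widetilde\psi(t)\fast\xi$ by
\eqref{same}, and
\[
\big\|\xi-\big(\widetilde\psi(t)-i\delta g(t)\big)\big\|=\|v\|-r(t)
\leq\delta^2\|g(t)\|^2/(2r_0).
\]
So Lemma \ref{track} applies to $\widetilde\psi$, with $P\widetilde\psi-g=0$.

\step{3) The endpoints.} Write $\phi_0=Qx+\sqrt{1-\|Qx\|^2}\,\zeta_0$ with
$\zeta_0\in\KK\cap\Sp$. Set
$\phi_0'=Q\psi(0)+\sqrt{1-\|Q\psi(0)\|^2}\,\zeta_0$, and define $\phi_1'$ in the same
way from $\phi_1$ and $\psi(T)$. By \eqref{same} and Lemma \ref{track},
$\inf_u\|\G^u_T\phi_0'-\phi_1'\|=0$. Finally, $(\phi_0',\phi_1')\to(\phi_0,\phi_1)$
as $(\psi(0),\psi(T))\to(x,y)$.
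\end{proof}

The dual of the relaxed problem involves exactly the test curves.

\begin{lemma}\label{dual}
For all $p_0,p_1\in\Hi$,
\[
\max_{(x,y)\in\CC_T}\big[(p_1,y)-(p_0,x)\big]
\geq\inf_{z\in\ZZ_T}\big[\|p_0-z(0)\|+\ell(z)+\|p_1-z(T)\|\big].
\]
\end{lemma}

\begin{proof}
See Appendix \ref{appdual}.
\end{proof}

\subsection{Proof of Theorem \ref{abstract}}

\step{1) The optimal fidelity.} Fix $\psi_0,\psi_1\in\Sp$. We claim that
\begin{equation}\label{fidelity}
\sup_u(\psi_1,\G^u_T\psi_0)\geq\inf_{z\in\ZZ_T}J(z),\qquad
J(z)=(z(0),\psi_0)+\ell(z)+\|\psi_1-z(T)\| .
\end{equation}
Let $(\psi_0,y)\in\CC_T$. As $\KK$ is infinite dimensional, there is $\xi\in\KK$
orthogonal to $y$ and $\psi_1$ with $\|y+\xi\|=1$. By Proposition \ref{realize},
$y+\xi$ is approximately reachable from $\psi_0$ at time $T$. So the left-hand side
of \eqref{fidelity} is at least
\[
\max_{(\psi_0,y)\in\CC_T}(\psi_1,y)
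=\max_{(x,y)\in\CC_T}\ \inf_{p\in\Hi}\big[(\psi_1,y)+(p,\psi_0-x)\big]
=\inf_{p\in\Hi}\ \max_{(x,y)\in\CC_T}\big[(\psi_1,y)+(p,\psi_0-x)\big].
\]
The last equality is the minimax theorem \cite{Sion}: the function is affine and
weakly continuous in each variable, and $\CC_T$ is convex and weakly compact. Now
\eqref{fidelity} follows from Lemma \ref{dual} and from
$\|p-z(0)\|+(p,\psi_0)\geq(z(0),\psi_0)$.

\step{2) The reachable set.} If $\psi_1\in\Sp$ belongs to the convex set in the
statement, then
\[
J(z)\geq(z(T),\psi_1)+(\psi_1-z(T),\psi_1)=1,\qquad\forall z\in\ZZ_T .
\]
By \eqref{fidelity}, $\psi_1$ is approximately reachable. This proves point
{\bf 2)}.

\step{3) The distance formula.} Let $D\in[0,\pi]$ be the right-hand side of
\eqref{formula}. By \eqref{fidelity}, it suffices to show that $J(z)\geq\cos D$ for
all $z\in\ZZ_T$. If $z$ vanishes at some time, then \eqref{duhamel} gives
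$\ell(z)\geq\|z(0)\|+\|z(T)\|$, whence $J(z)\geq1$.

Otherwise $z=\rho\hat z$ with $\rho>0$ and $\hat z\in\ZZ^1_T$. Since
$(i\hat z,P\hat z)=0$, we have $\|Pz\|^2=\dot\rho^2+\rho^2\|P\hat z\|^2$. Let
$\alpha_0=d(\hat z(0),\psi_0)$ and $\alpha_1=d(\hat z(T),\psi_1)$. By the definition
of $D$, there is $\kappa\in[-1,1]$ such that
\[
\theta(t)=\alpha_0+\kappa\int_0^t\|P\hat z\|\,ds
\qquad\text{satisfies}\qquad|\theta(T)-\alpha_1|\leq D .
\]
Consider the plane curve $w=\rho e^{i\theta}$ and the point
$w_1=e^{i(\theta(T)-\alpha_1)}$. Then
\[
\operatorname{Re}w(0)=(z(0),\psi_0),\qquad|\dot w|\leq\|Pz\|,\qquad
|w_1-w(T)|=\|\psi_1-z(T)\| .
\]
Therefore $J(z)\geq\operatorname{Re}w_1\geq\cos D$, and point {\bf 1)} is proved.

\step{4) The minimal time.} The absolute value in \eqref{formula} is at most
$\pi$, with equality for $\psi_0=z(0)$ and $\psi_1=-z(T)$. So the supremum of
\eqref{formula} over $\psi_0,\psi_1$ is $(\pi-\Theta(T))_+$. Splitting a curve in two
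gives $\Theta(T+T')\geq\Theta(T)+\Theta(T')$. The curves $e^{-i\lambda t}y$, with
$y\in D_\perp\cap\Sp$, give $\Theta(T)\leq\sigma T$. Point {\bf 3)} follows. \qed

\section{Fast control inside the region of the field}\label{inside}

We work in the geometric setting. For a function $F=a(s,x)e^{iS(s,x)/h}$, with $S$
real and $t=hs/2$, a direct computation gives
\begin{equation}\label{wkb}
PF=e^{iS/h}\Big[-\frac2{h^2}\Big(\dd_sS+\frac12|\nabla S|^2\Big)a
+\frac{2i}h\,\mathcal T_Sa+\Delta a\Big],\qquad
\mathcal T_Sa=\dd_sa+\nabla S\cdot\nabla a+\frac12a\Delta S .
\end{equation}

\subsection{From phases to states}

Given an open set $\omega_0\subset\omega$, we say that \emph{phases are controllable
in $\omega_0$} when $f\fast e^{i\varphi}f$ for all $f\in L^2(\omega_0)$ and all real
measurable $\varphi$. The next lemma localizes the principle of Beauchard and
Pozzoli \cite{BP} that phases control states. As in their work, the densities are
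moved by Moser's method \cite{Mos}. The proof below also works across the vertices
of a graph.

\begin{lemma}\label{moser}
If $\omega_0$ is connected and phases are controllable in $\omega_0$, then
$f_0\fast f_1$ for all $f_0,f_1\in L^2(\omega_0)$ with the same norm.
\end{lemma}

\begin{proof}
We can assume $f_0,f_1\geq0$. By density and closedness, we can also assume that
they are smooth and positive on $\overline U$ and zero elsewhere, where $U$ is a
connected open set with $\overline U\subset\omega_0$. On a manifold, we take $U$ with
smooth boundary. On a graph, we take $U$ without external vertices and with boundary
points interior to the edges, each having $U$ on one side only. We also take
$f_0,f_1$ constant near each vertex.

For $s\in[0,1]$, let $\rho=(1-s)f_0^2+sf_1^2$. Let $S(s,\cdot)$ be the solution with
zero mean of
\[
\operatorname{div}(\rho\nabla S)=f_0^2-f_1^2\quad\text{in }U,\qquad
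\dd_nS=0\quad\text{on }\dd U,
\]
with Neumann--Kirchhoff conditions at the vertices. It exists because $U$ is
connected and the right-hand side has zero mean. It is smooth in $(s,x)$ up to the
boundary, edgewise in the case of a graph. The function $a=\sqrt\rho$ satisfies
$\mathcal T_Sa=0$.

Let $\chi=\chi_0(\dist(\cdot,\dd U)/\eta)$ in $U$ and $\chi=0$ elsewhere. Here
$\eta$ is small and $\chi_0$ is smooth, with $\chi_0=0$ near $0$ and $\chi_0=1$ on
$[1,\infty)$. (If $\dd U=\emptyset$, take $\chi=1$.) By the Neumann condition,
$\mathcal T_S(\chi a)=a\nabla S\cdot\nabla\chi$ is bounded uniformly in $\eta$. Its
support has measure $O(\eta)$.

The curve $\psi=\chi ae^{iS/h}$ belongs to $\XX_{h/2}$. Indeed, the vertex conditions
hold because $S$ satisfies them and $a$ is constant near each vertex. Let
$V=-h^{-2}(2\dd_sS+|\nabla S|^2)$ on $U$. By \eqref{wkb},
\[
\int_0^{h/2}\|P\psi-V\psi\|\,dt\leq C\sqrt\eta+C_\eta h .
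\]
We apply Lemma \ref{track} with $g=V\psi$, $\xi=e^{-i\delta V(t)}\psi(t)$ and
$\phi_j=\chi f_j$. This gives
$\inf_u\|\G^u_{h/2}f_0-f_1\|\leq C\sqrt\eta+C_\eta h$. Let $h\to0$, and then
$\eta\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{potentials}}

\step{1) Generic potentials.} We use the Baire argument by which Kaufman \cite{Kau}
constructed Kronecker sets. Let $(e^{i\varphi_j})_j$ be dense in the set of
unimodular functions of $L^2(\omega)$. The sets
\[
O_{j,n}=\big\{\mu:\ \exists a\in\R,\ \
\|e^{ia\mu}-e^{i\varphi_j}\|_{L^2(\omega)}<1/n\big\}
\]
are open. They are also dense. Indeed, given $\mu$ and a large $a$, there is a real
$\nu\in C_c(\omega)$ with $|\nu|\leq\pi$ and
$\|e^{i\nu}-e^{i(\varphi_j-a\mu)}\|_{L^2(\omega)}<1/n$, and then
$\mu+\nu/a\in O_{j,n}$.

For $\mu\in\bigcap O_{j,n}$, every unimodular function on $\omega$ is an almost
everywhere limit of functions $e^{ia\mu}$. By Lemma \ref{basic} and dominated
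convergence, phases are controllable in $\omega$. Lemma \ref{moser} concludes.

\step{2) Monotone potentials.} Changing the sign of $u$, we assume $\mu'>0$. We use
the following fact, proved in Appendix \ref{appwall}.

\begin{lemma}\label{wall}
In the second case of Proposition \ref{potentials}, there is $r\in(0,L)$ such that
phases are controllable in $(0,r)$.
\end{lemma}

\step{2) (a) Gathering the state near the vertex.} We claim that, for all
$f\in\KK$ and $\epsilon>0$, some control of duration less than $\epsilon$ steers $f$
within $\epsilon$ of $L^2(0,r)$. The idea is to push the state down the gradient of
$\mu$, as is done for classical particles in \cite{BBS}.

By density, let $f\in C_c^\infty(0,\beta)$ with $r\leq\beta<L$. Extend
$\mu|_{[0,\beta]}$ to a smooth function on $\R$ with $0<m\leq\mu'\leq M$ and
$|\mu''|\leq M$. Fix $\tau>0$ with $\tau M<\min(1,r)$. For $s\leq\tau$, the map
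$y\mapsto y-s\mu'(y)$ is a diffeomorphism of $\R$. Hence the equations
\[
\dd_sS+\tfrac12(\dd_xS)^2=0,\qquad S(0)=-\mu,\qquad\mathcal T_Sa=0,\qquad a(0)=f
\]
have smooth solutions on $[0,\tau]\times\R$, and $a(s)$ is supported in
$[-Ms,\beta-ms]$. With $F=ae^{iS/h}$, set $\psi(t,x)=F(s,x)-F(s,-x)$ on $(0,L)$ and
$\psi=0$ elsewhere. Then $\psi\in\XX_{h\tau/2}$, and $\|P\psi\|\leq C$ uniformly in
$h$, by \eqref{wkb}. We have $f\fast e^{-i\mu/h}f=\psi(0)$. By \eqref{duhamel}, the
free evolution during the time $h\tau/2$ brings $\psi(0)$ within $O(h)$ of
$\psi(h\tau/2)$. This state belongs to $L^2(0,\beta')$ with
$\beta'=\max(r,\beta-m\tau)$.

We approximate the new state by an element of $C_c^\infty(0,\beta')$ and repeat the
step, with the same $m,M,\tau$ and a new $h$. The interval $(0,r)$ is reached after
at most $\lceil\beta/(m\tau)\rceil$ steps. Each step has arbitrarily small duration
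and error, so the claim follows.

\step{2) (b) Conclusion.} Let $f_0,f_1\in\KK$ have the same norm. By the claim,
$f_0$ and $\overline{f_1}$ can be steered quickly close to some states
$g_0,g_1\in L^2(0,r)$, which we may take with that same norm. By Lemmas \ref{wall}
and \ref{moser}, $g_0\fast\overline{g_1}$. By point {\bf 4)} of Lemma \ref{basic},
the reversed control of $\overline{f_1}$ steers $\overline{g_1}$ close to $f_1$. Thus
$f_0\fast f_1$. \qed

\section{The minimal time on compact graphs}\label{graphs}

We prove Theorem \ref{resolvent}. By Theorem \ref{abstract}, it remains to show that
$\Theta(C/\sigma)\geq\pi$ when $\sigma>0$. The argument is modelled on the passage
from resolvent estimates to observability in \cite{BZ,Mil}. That passage needs a
source which is square integrable in time, whereas $\ell(z)$ is an $L^1$ norm. The
following lemma compensates for this. The constants $C$ have the dependence stated
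in the theorem. A test function on an uncontrolled edge shows that $\sigma\leq C$.

\begin{lemma}\label{seminorm}
There are seminorms $N_\lambda$ on $\Hi$, depending measurably on $\lambda\in\R$,
such that for all $y\in D_\perp$ and $f\in\Hi$,
\[
\|y\|\leq N_\lambda\big((A-\lambda)y\big),\qquad
N_\lambda(f)\leq\frac C\sigma\|f\|,\qquad
\int_\R N_\lambda(f)^2\,d\lambda\leq\frac C\sigma\|f\|^2 .
\]
\end{lemma}

\begin{proof}
Let $\Lambda$ be the set of the $\lambda\in\R$ at distance less than $\sigma$ from the
spectrum of $A$. For $k\geq1$, let $\Pi_k$ be the orthogonal projector onto the
functions which are, on each edge, linear combinations of $e^{\pm ikx}$. With
$L_{\max}$ the largest length, set
\[
N_\lambda(f)=\begin{cases}
\|(A-\lambda)^{-1}f\|,&\lambda\notin\Lambda,\\
\sigma^{-1}\|f\|,&\lambda\in\Lambda,\ \lambda<1,\\
\sigma^{-1}\|\Pi_kf\|+L_{\max}k^{-1}\|f\|,&\lambda=k^2\in\Lambda,\ k\geq1.
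\end{cases}
\]
The second inequality is clear, since $\sigma\leq C$.

\step{1) The first inequality.} Only the third case needs a proof. Let
$f=(A-k^2)y$ and $\widetilde f=f-\Pi_kf$. Both vanish on $\omega$. On each edge, define
\[
\widetilde y(x)=-\frac1k\int_0^x\sin\big(k(x-x')\big)\widetilde f(x')\,dx' .
\]
Since $\widetilde f$ is orthogonal to $e^{\pm ikx}$ on the edge, $\widetilde y$ and its
derivative vanish at both ends. Hence $\widetilde y\in D_\perp$, with
$(A-k^2)\widetilde y=\widetilde f$ and $\|\widetilde y\|\leq L_{\max}\|f\|/k$. By the
definition of $\sigma$, $\|y-\widetilde y\|\leq\sigma^{-1}\|\Pi_kf\|$.

\step{2) The third inequality.} By the spectral theorem, the integral over
$\R\setminus\Lambda$ is at most $2\sigma^{-1}\|f\|^2$. By Dirichlet--Neumann bracketing,
the number of eigenvalues in $[0,k^2]$ differs from $k|X|/\pi$ by at most the number of
edges, where $|X|$ is the total length. Hence the sets $\Lambda\cap(-\infty,1)$ and
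$\Lambda\cap[n^2,(n+1)^2)$, for $n\geq1$, have measure at most $C\sigma$. The integral
over $\Lambda$ is therefore at most
\[
\frac C\sigma\Big(\|f\|^2+\sum_{n\geq1}\ \sup_{n\leq k\leq n+1}\|\Pi_kf\|^2\Big).
\]
Let $\widehat f_e(k)=\int_ef(x)e^{-ikx}dx$. The Gram matrix of $e^{\pm ikx}$ on an edge
is uniformly invertible for $k\geq1$, so
$\|\Pi_kf\|^2\leq C\sum_{e,\pm}|\widehat f_e(\pm k)|^2$. By the Sobolev embedding on unit
intervals and Plancherel's theorem,
\[
\sum_{n\in\mathbb Z}\ \sup_{[n,n+1]}|\widehat f_e|^2
\leq C\|\widehat f_e\|^2_{H^1(\R)}\leq C\|f\|^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{resolvent}]
Let $z\in\ZZ^1_T$ and $\chi(t)=\sin(\pi t/T)$. Set
\[
Z(\lambda)=\int_0^Te^{i\lambda t}\chi z\,dt\in D_\perp,\qquad
G(\lambda)=\int_0^Te^{i\lambda t}\dot\chi z\,dt .
\]
An integration by parts gives
$(\lambda-A)Z(\lambda)=\int_0^Te^{i\lambda t}\chi Pz\,dt+iG(\lambda)$. By Lemma
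\ref{seminorm},
\[
\|Z(\lambda)\|\leq\int_0^TN_\lambda(Pz(t))\,dt+\frac C\sigma\|G(\lambda)\| .
\]
We take the $L^2$ norm in $\lambda$. We use Minkowski's inequality and the last
estimate of the lemma for the integral, and Plancherel's theorem for $Z$ and $G$. Since
$\|z(t)\|=1$, we obtain
\[
\sqrt{\pi T}\leq\frac{C}{\sqrt\sigma}\,\ell(z)+\frac{C\pi}{\sigma T}\sqrt{\pi T}.
\]
Thus $\ell(z)\geq\pi$ as soon as $\sigma T$ exceeds a constant with the required
dependence.
\end{proof}

\appendix

\section{Appendix: Duality}\label{appdual}

\begin{proof}[Proof of Lemma \ref{dual}]
Let $M$ be the maximum in the statement. It is the norm of the real linear form
$\psi\mapsto(p_1,\psi(T))-(p_0,\psi(0))$ on $\YY_T$, equipped with the uniform norm. The
dual of $C^0([0,T],\Hi)$ is the space of $\Hi$-valued measures of bounded variation, with
the total variation norm (Singer's theorem, see \cite{Hen}). By the Hahn--Banach theorem,
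there is such a measure $m$ with $|m|([0,T])=M$ and
\begin{equation}\label{hb}
(p_1,\psi(T))-(p_0,\psi(0))=\int_{[0,T]}\big(dm(t),e^{itA}\psi(t)\big),
\qquad\forall\psi\in\YY_T .
\end{equation}
Set $\zeta(t)=p_0+m([0,t])$ and $z(t)=e^{-itA}\zeta(t)$. These functions are right
continuous and have left limits.

\step{1) The curve $z$ lies in $\KK^\perp$.} Taking $\psi(t)=e^{-itA}x$ with $x\in D(A)$ in
\eqref{hb}, we find $\zeta(T)=e^{iTA}p_1$. Next take
\[
\psi(t)=-i\int_0^te^{-i(t-s)A}\chi(s)\xi\,ds,
\]
with $\xi\in\KK_0$ and $\chi$ continuous and complex valued. This curve belongs to $\YY_T$,
since $P\psi=\chi\xi$. Let $k(s)=-i\chi(s)e^{isA}\xi$. By Fubini's theorem, \eqref{hb}
becomes
\[
\int_0^T(\zeta(T),k(s))\,ds=\int_0^T(\zeta(T)-\zeta(s),k(s))\,ds .
\]
Thus $\int_0^T(z(s),i\chi(s)\xi)\,ds=0$. As $\KK_0$ is dense in $\KK$, it follows that
$z(s)\in\KK^\perp$ for $0\leq s<T$, and that $z(T^-)\in\KK^\perp$. Separating the atoms of $m$
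at $0$ and $T$,
\begin{equation}\label{split}
M=\|p_0-z(0)\|+|m|((0,T))+\|p_1-z(T^-)\| .
\end{equation}

\step{2) Regularization.} Given $\epsilon>0$, choose $y_0,y_1\in D_\perp$ within $\epsilon$ of
$z(0)$ and $z(T^-)$, respectively. Redefine $z=y_0$ for $t<0$ and $z=y_1$ for $t\geq T$. Tested
against vectors of $D(A)$, the distribution $Pz$ is the $\Hi$-valued measure
\[
n=ie^{-itA}m|_{(0,T)}+i(z(0)-y_0)\delta_0+i(y_1-z(T^-))\delta_T
-Ay_0\,dt|_{t<0}-Ay_1\,dt|_{t>T}.
\]
Let $\varrho_\eta\geq0$ be a mollifier supported in $[-\eta,\eta]$, and let
$z_\eta=\varrho_\eta*z\in C^\infty(\R,\KK^\perp)$. For $\phi\in D(A)$, we have
$\langle A\phi,z_\eta\rangle=\langle\phi,i\dot z_\eta-\varrho_\eta*n\rangle$. Since $A$ is
self-adjoint, $z_\eta\in\ZZ_T$ and $Pz_\eta=\varrho_\eta*n$. Therefore
\[
\ell(z_\eta)\leq|m|((0,T))+2\epsilon+\eta\big(\|Ay_0\|+\|Ay_1\|\big).
\]
For small $\eta$, the vectors $z_\eta(0)$ and $z_\eta(T)$ are within $2\epsilon$ of $z(0)$ and
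$z(T^-)$. By \eqref{split}, the infimum in the statement is at most $M+7\epsilon$.
\end{proof}

\section{Appendix: Reflection at a Dirichlet vertex}\label{appwall}

We prove Lemma \ref{wall}. The state is thrown at high speed against the vertex, and is stopped
after the reflection. We first choose the control so that all the classical particles can be
stopped together. A perturbation of this control then produces the desired phase.

\step{1) Normalization.} Dilating the graph by the factor $1/(2r)$ and multiplying $\mu$ by a
constant only rescale the time and the control. So they do not affect the relation $\fast$. The
new potential can be taken with derivative $\mu'(2rx)/\mu'(0)$, which tends to $1$ in $C^2$ on
bounded intervals as $r\to0$. Given a small $\delta>0$, we can thus assume the following. The
interval $(0,r)$ is $I=(0,1/2)$, we have $L>3$, and $\mu|_{[0,3]}$ extends to a smooth function on
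$\R$, still called $\mu$, with
\[
\mu'(0)=1,\qquad\mu'-1\in C_c^\infty(\R),\qquad\|\mu'-1\|_{C^2(\R)}\leq\delta .
\]
The constants in the notation $O(\delta)$ below are absolute.

\step{2) The classical reflection.} Let $b\in C^0([0,1],\R)$ with $|b|\leq2$, and let
$s_0\in\{0,1\}$. Consider, on $[0,1]\times\R$,
\begin{equation}\label{hj}
\dd_s\Sigma+\tfrac12\big(\dd_x\Sigma-b(s)\mu'(x)\big)^2=0,\qquad\Sigma(s_0,\cdot)=0 .
\end{equation}
Its characteristics solve
\[
\dot x=q-b\mu'(x),\qquad\dot q=b\mu''(x)\big(q-b\mu'(x)\big),\qquad x(s_0)=y,\qquad q(s_0)=0 .
\]
Gronwall's lemma gives $q=O(\delta)$, $\dd_yq=O(\delta)$ and $\dd_yx=1+O(\delta)$. So
$y\mapsto x(s)$ is a diffeomorphism of $\R$ for small $\delta$, and \eqref{hj} has a solution which
is $C^1$ in $s$ and smooth in $x$. It satisfies $\dd_x\Sigma=O(\delta)$ and
$\dd_x^2\Sigma=O(\delta)$. By the equation, also $\dd_s\dd_x\Sigma=O(\delta)$. The trace
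$\dd_x\Sigma(\cdot,0)$ depends continuously on $b$ in the uniform norm, and it is $C^{k+1}$ when $b$
is $C^k$.

For $W\in C^0([0,1],\R)$ with $|W-1|\leq1/2$, let $\Sigma^-$ correspond to $(b,s_0)=(W,0)$, and let
$\Sigma^+$ correspond to $(b,s_0)=(W-2,1)$. The map
\[
W\longmapsto1+\tfrac12\big(\dd_x\Sigma^-+\dd_x\Sigma^+\big)(\cdot,0)
\]
is continuous, and its values are within $O(\delta)$ of $1$ in $C^1([0,1])$. By Schauder's theorem it
has a fixed point $W$, which is smooth by the gain of one derivative. Set
\[
w=\dot W=O(\delta),\qquad S^-=\Sigma^--W\mu,\qquad S^+=\Sigma^+-(W-2)\mu+\kappa,
\]
where $\kappa$ is a constant. Both functions solve
\begin{equation}\label{eikonal}
\dd_sS+\tfrac12(\dd_xS)^2+w(s)\mu=0,
\end{equation}
and $\dd_xS^\pm=\pm1+O(\delta)$. The fixed point equation says that $\dd_xS^+=-\dd_xS^-$ at $x=0$.
By \eqref{eikonal}, $S^+-S^-$ is then constant on $x=0$. We choose $\kappa$ so that
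\begin{equation}\label{match}
S^+(s,0)=S^-(s,0),\qquad\forall s\in[0,1].
\end{equation}

For $y\in I$, the curve $\dot x=\dd_xS^-$ issued from $y$ reaches $0$ at a time
$\theta(y)\in(0,1)$, and $\theta'=1+O(\delta)$. After that time we continue it by
$\dot x=\dd_xS^+$. We call $x(s,y)\in[0,2]$ the resulting broken trajectory. It satisfies
$\ddot x=-w\mu'(x)$ for $s\neq\theta(y)$.

\step{3) The reflected wave.} Let $f\in C_c^\infty(I)$ and $v\in C^\infty([0,1],\R)$. Let $a^\pm$
solve
\[
\mathcal T_{S^\pm}a^\pm+iv(s)\mu a^\pm=0,\qquad a^-(0,\cdot)=f,\qquad a^+(s,0)=a^-(s,0),
\]
with $a^+=0$ on the characteristics which do not meet $x=0$. Both amplitudes are smooth, because
$a^-(\cdot,0)$ has compact support in $(0,1)$. On $x\geq0$, we have $a^+(0,\cdot)=0$ and
$a^-(1,\cdot)=0$. Integrating along the broken trajectories,
\[
-a^+(1,\cdot)=R\big(e^{-i\Phi_v}f\big),\qquad
\Phi_v(y)=\int_0^1v(s)\mu\big(x(s,y)\big)\,ds .
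\]
Here $R$ is the linear map $f\mapsto-a^+(1,\cdot)$ obtained for $v=0$, which commutes with complex
conjugation. The function $\Phi_v$ is smooth on $I$.

With $t=hs/2$, set
\[
u(t)=2h^{-2}\big(w(s)+hv(s)\big),\qquad\psi=a^-e^{iS^-/h}-a^+e^{iS^+/h}\quad\text{on }(0,3),
\]
and $\psi=0$ elsewhere. By \eqref{match}, $\psi$ vanishes at the vertex. It also vanishes for $x>2$,
so $\psi\in\XX_{h/2}$. By \eqref{wkb} and \eqref{eikonal}, $\|P\psi-u\mu\psi\|$ is bounded uniformly
in $h$. Hence \eqref{duhamel} gives $\G^u_{h/2}\psi(0)=\psi(h/2)+O(h)$, where
\[
\psi(0)=e^{-iW(0)\mu/h}f,\qquad
\psi(h/2)=e^{i\kappa/h}e^{i(2-W(1))\mu/h}R\big(e^{-i\Phi_v}f\big).
\]
The two factors of the form $e^{ia\mu}$ are produced and removed by fast transitions (Lemma
\ref{basic}). Letting $h\to0$ along a sequence with $e^{i\kappa/h}=1$, we get
$f\fast R(e^{-i\Phi_v}f)$.

In particular, $\overline g\fast R\overline g$ for all $g\in C_c^\infty(I)$, and time reversal gives
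$Rg\fast g$. Taking $g=e^{-i\Phi_v}f$, we conclude that
\begin{equation}\label{print}
f\fast e^{-i\Phi_v}f,\qquad\forall f\in C_c^\infty(I),\quad\forall v\in C^\infty([0,1],\R).
\end{equation}

\step{4) Density of the phases.} We show that the functions $\Phi_v$ are dense in $L^2(I,\R)$. Let
$\rho$ be orthogonal to all of them. Then $\int_I\mu(x(s,y))\rho(y)\,dy=0$ for all $s\in[0,1]$. Take
$\theta$ as the variable of integration, and write $\rho\,dy=\widetilde\rho\,d\theta$, with
$\widetilde\rho\in L^2(0,1)$ extended by zero. The derivative of $s\mapsto\mu(x(s,y))$ jumps by
$2c(\theta)$ at $s=\theta$, where $c=\dd_xS^+(\cdot,0)=1+O(\delta)$. Elsewhere, the second derivative
is $\mu''(x)\dot x^2-w\mu'(x)^2=O(\delta)$. Differentiating twice in the sense of distributions,
\[
2c(s)\widetilde\rho(s)+\int_0^1K(s,\theta)\widetilde\rho(\theta)\,d\theta=0,\qquad K=O(\delta).
\]
For small $\delta$, this forces $\widetilde\rho=0$.

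Consequently, every unimodular function on $I$ is an almost everywhere limit of functions
$e^{-i\Phi_v}$. By \eqref{print}, dominated convergence and the closedness of $\fast$, phases are
controllable in $I$. \qed

\begin{thebibliography}{99}\small

\bibitem{ADJL} K. Ammari, A. Duca, R. Joly, K. Le Balc'h, The graph geometric control condition,
arXiv:2503.18864.

\bibitem{AA} J. Anandan, Y. Aharonov, Geometry of quantum evolution, Phys. Rev. Lett. 65 (1990).

\bibitem{AM} N. Anantharaman, F. Maci\`a, Semiclassical measures for the Schr\"odinger equation on
the torus, J. Eur. Math. Soc. 16 (2014).

\bibitem{BMS} J. M. Ball, J. E. Marsden, M. Slemrod, Controllability for distributed bilinear
systems, SIAM J. Control Optim. 20 (1982).

\bibitem{BSS} H. Barnum, M. Saks, M. Szegedy, Quantum query complexity and semi-definite
programming, Proc. 18th IEEE Conference on Computational Complexity (2003).

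\bibitem{BCT} K. Beauchard, J.-M. Coron, H. Teismann, Minimal time for the bilinear control of
Schr\"odinger equations, Systems Control Lett. 71 (2014).

\bibitem{BL} K. Beauchard, C. Laurent, Local controllability of 1D linear and nonlinear
Schr\"odinger equations with bilinear control, J. Math. Pures Appl. 94 (2010).

\bibitem{BPP} K. Beauchard, T. Perrin, E. Pozzoli, Approximate controllability of a bilinear wave
equation and minimum time, arXiv:2601.19544.

\bibitem{BP} K. Beauchard, E. Pozzoli, Small-time approximate controllability of bilinear
Schr\"odinger equations and diffeomorphisms, arXiv:2410.02383.

\bibitem{BK} G. Berkolaiko, P. Kuchment, Introduction to Quantum Graphs, Amer. Math. Soc., 2013.

\bibitem{BBS} I. Beschastnyi, U. Boscain, M. Sigalotti, An obstruction to small-time
controllability of the bilinear Schr\"odinger equation, arXiv:1911.12994.

\bibitem{BCCS} U. Boscain, M. Caponigro, T. Chambrion, M. Sigalotti, A weak spectral condition for
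the controllability of the bilinear Schr\"odinger equation with application to the control of a
rotating planar molecule, Comm. Math. Phys. 311 (2012).

\bibitem{BDR} R. Buffe, A. Duca, T. Robert, Low-regularity evolution and control for the nonlinear
Schr\"odinger equation with singular bilinear interactions, arXiv:2611.33122.

\bibitem{BZ} N. Burq, M. Zworski, Geometric control in the presence of a black box, J. Amer. Math.
Soc. 17 (2004).

\bibitem{Duca} A. Duca, Bilinear quantum systems on compact graphs: well-posedness and global exact
controllability, arXiv:1710.06022.

\bibitem{DN} A. Duca, V. Nersesyan, Bilinear control and growth of Sobolev norms for the nonlinear
Schr\"odinger equation, J. Eur. Math. Soc. 27 (2025).

\bibitem{Hen} W. Hensgen, A simple proof of Singer's representation theorem, Proc. Amer. Math. Soc.
124 (1996).

\bibitem{Jin} L. Jin, Control for Schr\"odinger equation on hyperbolic surfaces, Math. Res. Lett. 25
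(2018).

\bibitem{Kau} R. Kaufman, A functional method for linear sets, Israel J. Math. 5 (1967).

\bibitem{KBG} N. Khaneja, R. Brockett, S. J. Glaser, Time optimal control in spin systems, Phys.
Rev. A 63 (2001).

\bibitem{Leb} G. Lebeau, Contr\^ole de l'\'equation de Schr\"odinger, J. Math. Pures Appl. 71 (1992).

\bibitem{MT} L. Mandelstam, I. Tamm, The uncertainty relation between energy and time in
non-relativistic quantum mechanics, J. Phys. USSR 9 (1945).

\bibitem{Mil} L. Miller, Controllability cost of conservative systems: resolvent condition and
transmutation, J. Funct. Anal. 218 (2005).

\bibitem{Mos} J. Moser, On the volume elements on a manifold, Trans. Amer. Math. Soc. 120 (1965).

\bibitem{NB} Y. Naceur, L. Balada Gaggioli, Reachability and optimal-time certificates for quantum
control, arXiv:2606.24645.

\bibitem{Ner10} V. Nersesyan, Global approximate controllability for Schr\"odinger equation in higher
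Sobolev norms and applications, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010).

\bibitem{Ner26} V. Nersesyan, Small-time global exact controllability of nonlinear Schr\"odinger
equations on the circle with bilinear controls, arXiv:2611.29575.

\bibitem{RS} M. Reed, B. Simon, Methods of Modern Mathematical Physics I, Academic Press, 1980.

\bibitem{Sion} M. Sion, On general minimax theorems, Pacific J. Math. 8 (1958).

\bibitem{Yol} D. Yolcu, The adversary bound revisited: from optimal query algorithms to optimal
control, arXiv:2211.16293.

\bibitem{ZKPM} H. Zhang, Z. Kuang, S. Puri, O. D. Miller, Conservation-law-based global bounds to
quantum optimal control, arXiv:2105.06054.

\end{thebibliography}

\end{document}
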